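\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\QD}{\mathrm{QD}}\newcommand{\QH}{\mathrm{QH}}\newcommand{\LF}{\mathrm{LF}}
\newcommand{\SLE}{\mathrm{SLE}}\newcommand{\CLE}{\mathrm{CLE}}\newcommand{\Weld}{\mathrm{Weld}}
\newcommand{\bP}{\mathbf P}\newcommand{\bW}{\mathbf W}\newcommand{\Ex}{\mathsf{Ex}}
\newcommand{\mm}{\mathsf m}\newcommand{\fn}{\mathfrak n}\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}\newcommand{\cK}{\mathcal K}\newcommand{\cC}{\mathcal C}
\newcommand{\be}{\boldsymbol\eta}\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\dd}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title{Topological recursion for conformal loop ensemble on\\ Liouville quantum gravity surfaces of every genus}
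\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sun, Wu and Xu computed the joint law of the area and boundary lengths of the quantum $n$-hole sphere, a Liouville quantum gravity surface built from a conformal loop ensemble (CLE). They asked whether conformal welding leads to a topological recursion that includes positive genus. We answer this question for all $\gamma^2\in(8/3,4)$. We define a quantum $n$-hole surface of every genus, which in genus zero is their surface up to an explicit constant. Exploring its CLE until the topology changes gives a recursion for its area transform. We solve the recursion in closed form in terms of intersection numbers on $\overline{\mathcal M}_{g,n}$. The associated polynomials converge to the Weil--Petersson volumes of every genus as $\gamma\to0$.
\end{abstract}

\section{Introduction}

Matrix models predict that the disk partition function of two-dimensional quantum gravity determines the partition function of every other topology. In genus zero this dependence is expressed by a string equation \cite{AJM,MSS}. In general it is expressed by the Virasoro constraints \cite{DVV} or the topological recursion \cite{EO}, whose solutions are intersection numbers on moduli spaces of curves \cite{Wit,Kon}. Mirzakhani \cite{Mir} derived such a recursion for Weil--Petersson volumes by cutting hyperbolic surfaces. One would like a similar derivation for the random surfaces of Liouville quantum gravity (LQG).

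For $\gamma^2\in(8/3,4)$, Miller, Sheffield and Werner \cite{MSW22} described the exploration of a conformal loop ensemble (CLE) on a quantum disk by stable L\'evy processes. Ang, Cai, Sun and Wu \cite{ACSWa,ACSWb} removed one or two loops from the disk and solved the resulting annulus and pair of pants. Sun, Wu and Xu \cite{SWX} removed any finite number of loops. They obtained the quantum $n$-hole sphere $\QH_n$ and expressed its area transform through a hypergeometric string equation. To our knowledge this is the most general result of its kind. All these surfaces are subsets of a disk, and \cite[Section 1.4]{SWX} asks for a cutting and welding construction that reaches positive genus and yields a topological recursion. We give such a construction and compute the area law in every genus.

\subsection{The quantum $n$-hole surface of genus $g$ and its area distribution}

Throughout the paper,
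\[
\kappa=\gamma^2\in(8/3,4),\qquad \theta=\frac4{\gamma^2},\qquad \fn=-2\cos\pi\theta,\qquad c=\frac{(6-\kappa)(3\kappa-8)}{2\kappa}.
\]
A surface of genus $g$ with $n\ge1$ boundary components can be cut into polygons along arcs. Welding quantum disks in the pattern of these polygons gives a quantum surface decorated by $\SLE_\kappa$ arcs. Dividing out the weight of the arcs leaves a measure $\bP_{g,n}$ that does not depend on the pattern (Section \ref{sec:def}). On a sample from $\bP_{g,n}$, draw a Brownian loop soup of central charge $c$, and restrict to the event that all its clusters are contractible. The outermost clusters then define a $\CLE_\kappa$ on the surface. We call this measure $\QH_{g,n}$, and write $\QH_{g,n}(\bl)$ for its disintegration over the boundary lengths $\bl=(\ell_1,\dots,\ell_n)$.

Let $A$ be the quantum area and let $\mu>0$. Put
\[
M=\sqrt{\frac{\mu}{\sin(\pi\gamma^2/4)}},\qquad
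R_\gamma=\frac{(2\pi)^{\theta-1}}{(1-\gamma^2/4)\Gamma(1-\gamma^2/4)^{\theta}},\qquad
\hbar=\frac{\Gamma(\theta)}{\sqrt2\,\pi R_\gamma}\Big(\frac2M\Big)^{\theta-\frac12}.
\]
With Witten's notation $\langle\tau_{k_1}\cdots\tau_{k_n}\rangle_g=\int_{\overline{\mathcal M}_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}$ and the rising factorial $(a)_j$, set
\begin{equation}\label{times}
\dd{\tau_{k_1}\cdots\tau_{k_n}}_g=\Big\langle\tau_{k_1}\cdots\tau_{k_n}\,e^{\sum_{d\ge2}t_d\tau_d}\Big\rangle_g,\qquad
t_{j+1}=-\frac{(\frac12+\theta)_j(\frac12-\theta)_j}{j!\,(2M)^j}\quad(j\ge1).
\end{equation}
This is a finite sum, and it vanishes if $\sum k_i>3g-3+n$.

\begin{theorem}\label{main}
Let $g\ge0$ and $n\ge1$ satisfy $2g-2+n>0$. For almost every $\bl$,
\begin{equation}\label{formula}
\QH_{g,n}(\bl)[e^{-\mu A}]=\hbar^{2g-2+n}\prod_{i=1}^n\frac{e^{-M\ell_i}}{\sqrt{2\pi\ell_i}}\sum_{k_1,\dots,k_n\ge0}\dd{\tau_{k_1}\cdots\tau_{k_n}}_g\,\ell_1^{k_1}\cdots\ell_n^{k_n}.
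\end{equation}
Moreover, $\QH_n=\fn^{n-1}\QH_{0,n}$ as measures on quantum surfaces, for every $n\ge2$.
\end{theorem}

For example, the one-holed torus satisfies
\[
\QH_{1,1}(\ell)[e^{-\mu A}]=\frac{\hbar\, e^{-M\ell}}{24\sqrt{2\pi\ell}}\Big(\ell+\frac{\theta^2-1/4}{2M}\Big).
\]
For $g=0$, the sum in \eqref{formula} equals $\partial_x^{n-3}[v'(x)e^{v(x)\sum\ell_i}]$ at $x=0$, where
\[
x=v\;{}_2F_1\big(\tfrac12+\theta,\tfrac12-\theta;2;\tfrac v{2M}\big);
\]
see \cite[Appendix A]{SWX}. Taking $u(s)=v(\fn R_\gamma\hbar s/\sqrt{2\pi})-M$ recovers Theorems 1.1 and 1.2 of \cite{SWX}, including their constants.

\subsection{The recursion}

Let $W_{g,n}(\bl)=\ell_1\cdots\ell_n\,\QH_{g,n}(\bl)[e^{-\mu A}]$ and $J=\{2,\dots,n\}$. Define
\begin{equation}\label{source}
\begin{split}
S_{g,n}(\ell,\ell_J)={}&\sum_{j\in J}\ell_jW_{g,n-1}(\ell+\ell_j,\ell_{J\setminus j})+\int_0^\ell W_{g-1,n+1}(u,\ell-u,\ell_J)\,du\\
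&+{\sum}'\int_0^\ell W_{g_1,1+|J_1|}(u,\ell_{J_1})\,W_{g_2,1+|J_2|}(\ell-u,\ell_{J_2})\,du.
\end{split}
\end{equation}
The primed sum is over $g_1+g_2=g$ and $J_1\sqcup J_2=J$, omitting the terms that contain $W_{0,1}$. Terms of negative genus are zero. Let $F(x)$ be the area transform of the normalized quantum disk of perimeter $x$. Let $Z$ be the centered $\theta$-stable process with L\'evy measure $R_\gamma|x|^{-1-\theta}(2\cdot1_{x<0}+\fn1_{x>0})dx$, and let $\zeta=\inf\{t:\ell+Z_t\le0\}$.

\begin{theorem}\label{recursion}
For $(g,n)\ne(0,1)$ and almost every $(\ell,\ell_J)$,
\begin{equation}\label{rec}
W_{g,n}(\ell,\ell_J)=\mathbb E\int_0^\zeta S_{g,n}(\ell+Z_t,\ell_J)\prod_{s\le t}F(|\Delta Z_s|)\,dt.
\end{equation}
\end{theorem}

We prove this as an identity of measures (Proposition \ref{measure}). We explore the CLE from the first boundary component until the topology of the unexplored surface changes. Its boundary length evolves as $\ell+Z$, and the three terms of \eqref{source} are the three possible changes. In coefficients, \eqref{rec} becomes the Virasoro constraints with shifted times. This is the form of the topological recursion for the curve $(\cosh\omega,\sinh\theta\omega)$ near $\omega=0$.

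The scheme is modelled on Tutte's equation and on \cite{Mir}. Its analog for loop-decorated maps is studied in \cite{BG}, and the Wiener--Hopf step parallels the peeling of planar maps in \cite{Bud}. In the continuum, the main task is to define the exploration on a general surface and to show that it loses no mass before the topology changes.

\subsection{Conformal welding and deformed Weil--Petersson volumes}

Weld into the $i$-th hole a quantum disk with a bulk insertion $\alpha_i\in(Q-\frac\gamma4,Q)$, where $Q=\frac\gamma2+\frac2\gamma$. By the FZZ formula \cite{ARS1}, this integrates \eqref{formula} against an explicit multiple of $K_{\mathrm i\lambda_i}(M\ell_i)\,d\ell_i$, with $\mathrm i\lambda_i=\frac2\gamma(Q-\alpha_i)$. Define
\begin{equation}\label{V}
V^\gamma_{g,n}(\boldsymbol\lambda)=\sum_{k_1,\dots,k_n}\dd{\tau_{k_1}\cdots\tau_{k_n}}_g\prod_{i=1}^n\frac{(\frac12+\mathrm i\lambda_i)_{k_i}(\frac12-\mathrm i\lambda_i)_{k_i}}{k_i!\,(2M)^{k_i}}\ \bigg|_{2M=8/(\pi^2\gamma^4)}.
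\end{equation}
This polynomial makes sense for every $\gamma\ne0$. For $g=0$ it is the deformed volume of \cite{SWX}. Deformations of this kind were proposed in all genera by Mertens and Turiaci \cite{MT} from the matrix model.

\begin{theorem}\label{wp}
For $2g-2+n>0$ and $|\operatorname{Im}\lambda_i|<\frac12$,
\[
\int\QH_{g,n}(\bl)[e^{-\mu A}]\prod_{i}K_{\mathrm i\lambda_i}(M\ell_i)\,d\ell_i
=\hbar^{2g-2+n}\Big(\frac{4}{\pi^2\gamma^4M}\Big)^{3g-3+n}V^\gamma_{g,n}(\boldsymbol\lambda)\prod_{i}\frac{\pi}{2\sqrt M\cosh\pi\lambda_i}.
\]
As $\gamma\to0$, the polynomial $V^\gamma_{g,n}(2\boldsymbol b/\pi\gamma^2)$ converges to $\operatorname{Vol}_{\rm WP}(\mathcal M_{g,n}(b_1,\dots,b_n))$.
\end{theorem}

\subsection{Outlook and perspectives}

\paragraph{1. Other values of $\kappa$.} Our theorems remove the restriction on the genus but keep the range $\kappa\in(8/3,4)$ of \cite{SWX}. We do not treat $\kappa\in[4,8)$. For $\kappa<8/3$ we do not know a positive weight that replaces the loop soup, so the limit in Theorem \ref{wp} concerns the polynomials only.

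\paragraph{2. The random modulus.} Our argument does not require the law of the conformal structure under $\QH_{g,n}$, and we do not compute it.

\paragraph{Organization of the paper.} Section \ref{sec:pre} recalls the results on disks that we use. Section \ref{sec:def} defines $\QH_{g,n}$, and Section \ref{sec:expl} constructs the exploration. Section \ref{sec:area} proves Theorems \ref{main} and \ref{recursion}, and Section \ref{sec:wp} proves Theorem \ref{wp}. The appendices contain a geometric lemma and a Bessel integral.

\section{Preliminaries}\label{sec:pre}

For a measure $\mathsf M$ we write $|\mathsf M|$ for its mass and $\mathsf M^\#=\mathsf M/|\mathsf M|$. We use probabilistic language for $\sigma$-finite measures.

\subsection{Quantum surfaces and quantum disks}

A \emph{surface} $\Sigma$ is a compact Riemann surface with nonempty boundary, whose boundary components are labelled. For a closed set $K$, the possibly disconnected surface $\Sigma\setminus K$ is completed by its prime ends. A \emph{patch} is a relatively open subset of $\Sigma$ with simply connected interior.

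A quantum surface $\cS=(\Sigma,\phi)$ is considered up to conformal isomorphism, with the rule $\phi\mapsto\phi\circ f+Q\log|f'|$. Besides its area measure and its boundary length measure $\nu_\phi$, we use the boundary chaos
\[
\nu^\beta_\phi=\lim_{\varepsilon\to0}\varepsilon^{\beta^2/4}e^{\beta\phi_\varepsilon/2}dx,\qquad \beta=\gamma-\frac2\gamma.
\]
Put $h=\frac{6-\kappa}{2\kappa}$. Since $\frac\beta2(Q-\frac\beta2)=1-h$, a change of coordinate multiplies $\nu^\beta_\phi$ by $|f'|^{-h}$. We treat these measures as part of the data, so a welded surface inherits them from its pieces.

Let $\QD$ be the quantum disk measure. Let $\QD_{0,1}(x)$ be $x\,\QD(x)$ with a root sampled from normalized boundary length. It is invariant under shifting the root by a fixed length. By \cite{ARS1} (see \cite[Section 2.2]{SWX}),
\begin{equation}\label{disk}
|\QD_{0,1}(x)|=R_\gamma x^{-1-\theta},\qquad F(x)=\QD(x)^\#[e^{-\mu A}]=\frac2{\Gamma(\theta)}\Big(\frac{Mx}2\Big)^\theta K_\theta(Mx).
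\end{equation}
In particular $F(x)=1+O(x^2)$ at $0$.

\subsection{Random loops, random arcs and conformal welding}

Let $\mm_\Sigma$ be the Brownian loop measure \cite{LW}, and let $\mm_\Sigma(K,K')$ be the mass of the loops that hit both $K$ and $K'$. It is finite for disjoint compact sets. The \emph{soup} is the Poisson process with intensity $\frac c2\mm_\Sigma$. In a disk, its outermost filled clusters are the interiors of the loops of a $\CLE_\kappa$ \cite{SW}. Near any point of $\Sigma$, the soup is that of a disk together with finitely many independent loops. Hence, as in the disk, clusters are locally finite, have disjoint closures and do not touch the boundary. Also, an independent loop that meets the closure of a cluster almost surely meets the cluster.

For $x,y\in\partial\Sigma$, we follow Lawler \cite{Law} and define a measure on simple arcs from $x$ to $y$ by
\[
\SLE^{x,y}_\Sigma(d\eta)=H_U(x,y)^h\,e^{-\frac c2\mm_\Sigma(\eta,\Sigma\setminus U)}\,\SLE^\#_U(d\eta)\qquad\text{on }\{\eta\subset U\}.
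\]
Here $U$ is any patch containing $x$ and $y$, $H_U$ is its boundary Poisson kernel, and $\SLE_U^\#$ is the law of chordal $\SLE_\kappa$. The definition is consistent by conformal restriction \cite{LSW}. The measure
\[
\Lambda_\cS(d\eta)=C\iint\SLE^{x,y}_\Sigma(d\eta)\,\nu^\beta_\phi(dx)\,\nu^\beta_\phi(dy)
\]
does not depend on coordinates. The constant $C$ is fixed in Lemma \ref{diskweld}.

A \emph{system} $\be$ is a finite ordered family of disjoint oriented arcs. We extend $\Lambda_\cS$ to systems by weighting $\prod_i\Lambda_\cS(d\eta_i)$ by $\exp(\frac c2\int(N-1)_+d\mm_\Sigma)$, where $N$ is the number of arcs that a loop hits. For $\be$ disjoint from $K$ and from $\be'$, the definitions give
\begin{equation}\label{restr}
\Lambda_{\cS\setminus K}(d\be)=e^{\frac c2\mm_\Sigma(K,\be)}\Lambda_\cS(d\be),\qquad
\Lambda_\cS(d(\be,\be'))=\Lambda_\cS(d\be)\,\Lambda_{\cS\setminus\be}(d\be').
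\end{equation}
Every neighborhood of a system has positive mass.

\begin{lemma}\label{diskweld}
For a suitable $C$, the law of a quantum disk with one arc sampled from $\Lambda$ is
\[
\int_{(0,\infty)^3}\Weld\big(\QD_{0,1}(a+t),\QD_{0,1}(b+t)\big)\,da\,db\,dt,
\]
where the disks are welded along boundary intervals of length $t$ that start at their roots.
\end{lemma}
\begin{proof}
Embedding $\QD$ in $\HH$ by the Haar measure of the M\"obius group gives a multiple of the Liouville field $\LF_\HH$ \cite[Theorem 1.2]{AHS2}. By Girsanov's theorem, $\nu^\beta_\phi(dx)\nu^\beta_\phi(dy)$ creates two $\beta$-insertions, each of dimension $1-h$. Together with $H_\HH(x,y)^h$, they give $(x,y)$ the invariant measure $|x-y|^{-2}dx\,dy$. By \cite[Theorem 2.13]{AHS2}, the marked surface therefore has the law of the weight $4$ quantum disk, up to a constant. An independent $\SLE_\kappa$ cuts it into two weight $2$ disks with the stated law, up to a constant \cite[Theorem 2.2]{AHS1}.
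\end{proof}

\subsection{Exploration of CLE on a quantum disk}

The \emph{exploration} of a disk from $x$ to $y$ is the totally asymmetric $\SLE_\kappa(\kappa-6)$. We use the following facts from \cite{She09,SW} and \cite[Theorem 7.4]{MSW17}. It is a continuous, target-invariant curve, made of a continuous \emph{trunk} and simple loops. The trunk is an $\SLE_{16/\kappa}(16/\kappa-6)$. The curve can be coupled with a $\CLE_\kappa$ so that it traces exactly the loops that the trunk hits, each at the first hit.

We index the curve by the time of the trunk, so that each loop is added at once. At a stopping time, the complementary components other than the interiors of traced loops contain independent CLEs, and the future is an exploration of the component containing $y$.

Let $L$ and $R$ be independent centered stable processes started at $0$, with L\'evy measures
\[
R_\gamma|x|^{-1-\theta}1_{x<0}\,dx\qquad\text{and}\qquad R_\gamma|x|^{-1-\theta}(1_{x<0}+\fn1_{x>0})\,dx.
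\]
Thus $Z=L+R$. Write $\underline L,\underline R$ for their running infima. Let $\mathbb P_t$ be the law of $(L,R)$ on $[0,t]$, together with an independent sample from $\QD_{0,1}(|\Delta Z_s|)^\#$ for each jump.

\begin{proposition}[{\cite[Theorems 1.2 and 1.4, Section 5]{MSW22}}]\label{msw}
Explore a sample from $\QD_{0,1}(l+r)$, from the root to the point at distance $l$ on its left. Parametrize the trunk by a suitable multiple of its quantum length. Record the changes of the left and right boundary lengths, the surfaces cut out or enclosed by loops, and the unexplored surface rooted at the tip. On the event that the target is not reached by time $t$, their joint law is
\[
1\{l+\underline L_t>0,\ r+\underline R_t>0\}\ \mathbb P_t\otimes\QD_{0,1}(l+r+Z_t).
\]
The same description holds at stopping times of $(L,R)$.
\end{proposition}

The last factor contains the Radon--Nikodym derivative of \cite[Proposition 5.1]{MSW22}. The clock and the pair $(L,R)$ can be recovered from the ordered perimeters of the cut-out surfaces, by counting and compensating small jumps. They are therefore determined by the explored region.

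\section{Quantum $n$-hole surfaces of genus $g$}\label{sec:def}

\subsection{Welding polygons}

A system \emph{fills} $\Sigma$ if the components of its complement, called \emph{faces}, are disks. Its endpoints cut $\partial\Sigma$ into \emph{segments}. Its \emph{pattern} is its class under homeomorphisms that preserve orientations and labels.

Given a filling pattern, assign a length to each arc and each segment according to Lebesgue measure. For each face of perimeter $x$, sample a disk from $\QD_{0,1}(x)$, rooted at a corner. Weld these disks along the arcs by quantum length. Existence and uniqueness of the welding are local statements along each arc. They are known when the two sides belong to different disks \cite{She16,AHS1}, and Lemma \ref{diskweld} reduces the general case to this one by subdividing a face. Let $\bW_{g,n}$ be the sum of the resulting laws of $(\cS,\be)$ over all filling patterns of type $(g,n)$.

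\begin{proposition}\label{glue}
There is a unique $\sigma$-finite measure $\bP_{g,n}$ on quantum surfaces such that
\[
\bW_{g,n}(d\cS,d\be)=\bP_{g,n}(d\cS)\,\Lambda_\cS(d\be)\qquad\text{on filling systems}.
\]
We have $\bP_{0,1}=\QD$.
\end{proposition}
\begin{proof}
The disk case follows by iterating Lemma \ref{diskweld}. In general, add a root to that lemma and disintegrate over the perimeter. The lemma then applies to a face with any prescribed side lengths. Hence, for $\be$ filling and $\be'$ disjoint from it,
\[
\bW(d\cS,d\be)\,\Lambda_{\cS\setminus\be}(d\be')=\bW(d\cS,d(\be,\be')).
\]
The right side does not depend on the order of the arcs. By \eqref{restr}, the measure
\begin{equation}\label{sym}
\bW(d\cS,d\be)\,\Lambda_\cS(d\be')
\end{equation}
is therefore symmetric in $(\be,\be')$ on pairs of disjoint filling systems.

We claim that any two filling systems are joined by a finite \emph{chain} of filling systems in which consecutive ones are disjoint. For isotopic systems, subdivide an ambient isotopy: during a short time the moving system avoids a fixed parallel copy of itself. On the annulus, each filling system is disjoint from a crossing arc, and all crossing arcs are isotopic. On other surfaces, each filling system is disjoint from a decomposition into hexagons. Any two such decompositions are related by isotopies and flips \cite{Hat}. Two that differ by a flip both avoid a parallel copy of their common arcs, and these arcs fill. This proves the claim.

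Choose a measurable $f(\cS,\be)>0$ such that $f\Lambda_\cS$ is a probability measure on filling systems. Let $k_m(\cS,\be,\be')$ be the probability that $m$ independent samples from it, placed between $\be$ and $\be'$, form a chain. Chains are stable under small perturbations, so $k=\sum_{m\ge1}2^{-m}k_m$ takes values in $(0,1]$. Apply the symmetry above to each link of a chain in turn. This moves $\bW$ from one end of the chain to the other, and shows that $k$ times \eqref{sym} is symmetric. Since $k$ is symmetric and positive, \eqref{sym} is symmetric on all pairs of filling systems.

Integrating \eqref{sym} against $f(\cS,\be')$ gives the proposition, with $\bP(d\cS)=\int f\,\bW(d\cS,d\be)$. Uniqueness is clear, and $\bP$ is $\sigma$-finite because $\bW$ is.
\end{proof}

The boundary lengths have an absolutely continuous law under $\bW$, and hence under $\bP$. For disconnected surfaces we use product measures, and the proposition remains true.

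\subsection{The Liouville field and the definition of $\QH_{g,n}$}

Give $\Sigma$ a metric $\rho|dz|^2$ of constant curvature with geodesic boundary. Let $\LF_\Sigma$ be the law of the sum of a mean-zero free-boundary Gaussian free field (GFF), the function $\frac Q2\log\rho$, and a constant with law $e^{-Q\chi(\Sigma)a}da$. The next proof adapts a resampling idea used for the annulus in \cite{ARS2}.

\begin{proposition}\label{liouville}
There is a measure $m_{g,n}$ on moduli space such that $\bP_{g,n}=\int\LF_\Sigma\,m_{g,n}(d\Sigma)$.
\end{proposition}
\begin{proof}
Choose measurably a representative $\Sigma$ of each conformal class, and embed the field in it by a uniformly random isomorphism. Cover $\Sigma$ by small coordinate disks and boundary half-disks $B_1,\dots,B_k$. Let $\mathsf R_j$ replace the field in $B_j$ by its harmonic extension plus an independent GFF, with zero boundary values inside $\Sigma$ and free boundary on $\partial\Sigma$. This kernel preserves $\LF_\Sigma$.

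It also preserves $\bP$. Indeed, restrict $\bW$ to systems that avoid $\overline B_j$, and embed the faces by Haar measure. Up to a constant, the fields are then independent samples from $\LF_\HH$. The sides to be welded are specified by starting points sampled from $\nu_\phi$ and by Lebesgue lengths. These data, the welding, and the position of $B_j$ depend only on the field near the welded sides. So $\mathsf R_j$ preserves the restriction of $\bW$. The corresponding restriction of $\Lambda_\cS$ does not involve the field in $B_j$, and Proposition \ref{glue} gives the claim.

Now apply $\mathsf R_1,\dots,\mathsf R_k$ in turn. The result is an affine function of the initial field plus an independent Gaussian field. The Cameron--Martin space of the latter is $\sum_jH^1_0(B_j)=H^1(\Sigma)$. The affine terms for two initial fields differ by an element of $H^1(\Sigma)$: harmonic extension in $B_j$ makes the difference locally $H^1$ in $B_j$, and preserves this property where it already held. Hence the law of the result is equivalent to $\LF_\Sigma$, whatever the initial field.

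Given $\Sigma$, the measure $\bP$ therefore has a density with respect to $\LF_\Sigma$. By invariance under $\mathsf R_j$, this density does not depend on the field in $B_j$. It is thus unchanged by the whole sweep, and so it is constant.
\end{proof}

A cluster is \emph{contractible} if its closure lies in an open disk embedded in $\Sigma$. Let $\cC$ be the event that all clusters of the soup are contractible, and let $p(\Sigma)$ be its probability. On $\cC$, let $\Gamma$ be the set of outermost filled clusters. They are closed Jordan disks.

\begin{definition}
$\QH_{g,n}$ is the law of $(\cS,\Gamma)$ when $\cS$ is sampled from $\bP_{g,n}$, the soup is sampled independently of the field given $\Sigma$, and we restrict to $\cC$. The law of $\cS$ is thus $p(\Sigma)\bP_{g,n}(d\cS)$.
\end{definition}

On an annulus, $p>0$ and $\Gamma$ is the CLE of Sheffield, Watson and Wu \cite{SWW}.

\section{Exploration of CLE on a surface}\label{sec:expl}

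This section does not involve the field. Fix a surface $\Sigma$ other than the disk, with $p(\Sigma)>0$, and a point $x\in\partial\Sigma$. The \emph{hull} $\cK_t$ of a curve from $x$ is the curve together with the disk components of its complement. Put $\Sigma_t=\Sigma\setminus\cK_t$.

A hit of the boundary of the unexplored surface is \emph{essential} if it reaches another boundary component, or closes an arc that does not cut off a disk. We stop at the first essential hit, and define the hull at that time as the closure of the earlier hulls. A curve is \emph{local} if its hull lies in a patch.

\subsection{Conformal restriction}

For a patch $U\ni x$, let $I_U$ be the component of $U\cap\partial\Sigma$ containing $x$. Let $\Ex_U$ be the law of the exploration of $U$, run until the trunk hits $\partial U\setminus I_U$. By target invariance, no target is needed.

\begin{lemma}\label{loc}
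Let $U\subset U'$ be patches, and let $\sigma$ be a stopping time not exceeding the terminal time in $U$. On $\{\cK_\sigma\subset U\}$, the laws of the stopped curves satisfy $\Ex_{U'}=e^{-\frac c2\mm_{U'}(\cK_\sigma,U'\setminus U)}\Ex_U$.
\end{lemma}
\begin{proof}
Take $U'=\HH$ and use capacity time. Let $\xi$ be the driving function and $o$ the force point. Up to reflection, $X=\xi-o\ge0$. Put $N=\xi+\frac{\kappa-6}2o$. The process is characterized by
\begin{equation}\label{sde}
dN=\sqrt\kappa\,dB,\qquad d(X^2)=2X\,dN+(3\kappa-8)\,dt.
\end{equation}
The zero set of $X$ has Lebesgue measure zero and corresponds to the trunk.

Map $U$ conformally onto $\HH$, and let $f_t$ conjugate the Loewner chain to its image. The image has driving function $f_t(\xi)$ and force point $f_t(o)$, from which we define $\tilde X$ and $\tilde N$. Put
\[
\mathcal M_t=\Big(\frac{f_t'(\xi)f_t'(o)X^2}{\tilde X^2}\Big)^h\exp\Big(\frac c2\mm_\HH(\cK_t,\HH\setminus U)\Big).
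\]
The first factor is a power of a ratio of Poisson kernels. It is at most $1$, and it is $1+O(X^2)$.

Each of $\mathcal M$, $\tilde N$ and $\tilde X^2$ has the form $G(t,N,X)$, where $G$ is adapted, $C^1$ in $t$ and smooth in $(N,X)$. In each case $\partial_XG=0$ at $X=0$. For $\tilde N$ this holds because $N$ and $\tilde N$ are formed with the same coefficients. Apply It\^o's formula to $G(t,N,\sqrt{X^2+\varepsilon})$. The drift of $\sqrt{X^2+\varepsilon}$ is $O((X^2+\varepsilon)^{-1/2})$ and is multiplied by $\partial_XG$, so the product is locally bounded uniformly in $\varepsilon$. Letting $\varepsilon\to0$ shows that the three processes are semimartingales with absolutely continuous drifts.

The drifts can therefore be computed on $\{X>0\}$. There the curve is a chordal $\SLE_\kappa$ from $\xi$ to $o$ \cite{SchW}, and $\mathcal M$ is the restriction martingale of \cite{LSW}. Hence $\mathcal M$ is a local martingale, and after weighting by it, $(\tilde N,\tilde X)$ satisfies \eqref{sde} in the capacity time of the image.

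Finally, $\mathcal M$ is bounded while the hull stays away from $\HH\setminus U$, and its first factor equals $1$ at trunk times. Optional stopping gives the lemma. The terminal time is included, as an increasing limit of trunk times.
\end{proof}

We can thus define a measure on local curves stopped at $\sigma$ by
\begin{equation}\label{Ex}
\Ex_\Sigma=e^{-\frac c2\mm_\Sigma(\cK_\sigma,\Sigma\setminus U)}\,\Ex_U\qquad\text{on }\{\cK_\sigma\subset U\}.
\end{equation}
To compare two patches, use the component of their intersection that contains $x$. The loop mass is additive, so $\Ex_\Sigma$ is multiplicative: after a stopping time $\sigma$, the curve continues according to $\Ex_{\Sigma_\sigma}$.

\subsection{Existence and termination}

The next lemma is proved in Appendix \ref{app:rect}.

\begin{lemma}\label{rect}
There is $\delta=\delta(\Sigma)>0$ with the following property. Let $\Sigma'$ be obtained from $\Sigma$ by removing a hull with no essential hit, and let $x'\in\partial\Sigma'$. Then $U=(-\delta,\delta)\times[0,1]$ embeds conformally in $\Sigma'$, with $0$ sent to $x'$, the horizontal sides sent into $\partial\Sigma'$, and essential vertical crossings.
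\end{lemma}

Under $\Ex_U$, the trunk hits the top side before the vertical sides with positive probability \cite[Lemma 2.5]{MW}, and loops do not touch the boundary. So we may fix $\delta'<\delta$ such that, with probability $p_0>0$, it hits the top while the hull is in $V=(-\delta',\delta')\times[0,1]$. A \emph{step} is an exploration stopped at the first time $\sigma_V$ at which it hits the top or its hull leaves $V$. We state the next lemma for $\Sigma$; it applies equally to each $\Sigma'$.

\begin{lemma}\label{step}
There is a probability law on steps such that, for every stopping time $\sigma\le\sigma_V$, the curve stopped at $\sigma$ has law $p(\Sigma)^{-1}p(\Sigma_\sigma)\Ex_\Sigma$.
\end{lemma}
\begin{proof}
Sample the soup on $\Sigma$. For a patch $U'\ni x$, the loops contained in $U'$ generate a CLE. Sample an exploration of this CLE from its conditional law. On $\cC$, let $\rho_{U'}$ be the first time at which the trunk, or a member of $\Gamma$ that it hits, fails to lie in $U'$.

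The event $\{\sigma<\rho_{U'}\}$ says that $\cK_\sigma\subset U'$ and that no soup loop leaving $U'$ meets $\cK_\sigma$. Given the curve, the latter has probability $e^{-\frac c2\mm_\Sigma(\cK_\sigma,\Sigma\setminus U')}$. On this event, the outermost filled clusters outside $\cK_\sigma$ are generated by a CLE in $U'\setminus\cK_\sigma$ and by the independent loops of $\Sigma_\sigma$ that leave $U'$. They are thus distributed as for a soup in $\Sigma_\sigma$. So on $\cC\cap\{\sigma<\rho_{U'}\}$ the joint law of the curve and $\Gamma$ is as follows.
\begin{quote}
$(*)$ The curve has law $\Ex_\Sigma$, restricted to $\cK_\sigma\subset U'$. The set $\Gamma$ consists of the traced loops and the outermost filled clusters of independent soups in the other complementary components, restricted to have contractible clusters.
\end{quote}
This depends on $U'$ only through the constraint $\cK_\sigma\subset U'$. Hence, given $\Gamma$, the trunks obtained from two patches $U'$ and $U''$ have the same law before $\rho_{U'}\wedge\rho_{U''}$. By continuity, this extends to that time itself.

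Now condition on $\cC$. Run the trunk obtained from $U$ until $\rho_V$ or until it hits the top, and attach all members of $\Gamma$ that it hits. Only a member hit at the final time can leave $V$. It is a closed Jordan disk, disjoint from $\partial\Sigma$ and from all earlier hulls. The final hull therefore lies in some patch $U'$ from a fixed countable family. On that event, our curve has the same law as the curve obtained from $U'$, which traces this last member when it hits it. So $(*)$ holds for every $\sigma\le\sigma_V$, without the constraint. Integrating out $\Gamma$ produces the factor $p(\Sigma_\sigma)$.
\end{proof}

\begin{proposition}\label{exist}
There is a probability law on curves from $x$ that consist of finitely many steps and end with an essential hit, at a time $T$, with the following property. For stopping times $\sigma\le\sigma'\le T$, the conditional law of the piece $[\sigma,\sigma']$, restricted to be local in $\Sigma_\sigma$, is $p(\Sigma_\sigma)^{-1}p(\Sigma_{\sigma'})\Ex_{\Sigma_\sigma}$.
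\end{proposition}
\begin{proof}
Concatenate steps, each taken in the current surface from the current tip, until one hits the top. The formula for conditional laws follows from Lemma \ref{step} and multiplicativity. It remains to show that there are finitely many steps.

Removing a hull only removes loops from the soup, so it increases $p$. A step in $\Sigma'$ thus hits the top with probability at least $p_0\exp(-\frac c2\mm_{\Sigma'}(\overline V,\Sigma'\setminus U))$.

Decomposing loops into crossings, we write this loop mass as $\sum_{k\ge1}\frac1k\operatorname{tr}\mathsf A^k$. Here $\mathsf A$ is the kernel of a Brownian motion, killed on $\partial\Sigma'$, that goes from the vertical sides of $U$ to $\overline V$ and then returns to those sides. The return takes place inside $U$. So $\mathsf A$ has density at most $C_1$ and mass at most $q<1$, where $C_1$ and $q$ depend only on $\delta$ and $\delta'$. The sum is at most $2C_1\sum_kq^{k-1}/k$, uniformly in $\Sigma'$. The number of steps is therefore dominated by a geometric variable.
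\end{proof}

\section{The recursion and the area distribution}\label{sec:area}

\subsection{The exploration on a quantum surface}

Fix $(g,n)\ne(0,1)$. Let $\QH^\bullet_{g,n}(\ell,\ell_J)$ be $\ell\,\QH_{g,n}(\ell,\ell_J)$ with a root sampled from normalized quantum length on the first boundary component. Define $\QH^{\bullet\bullet}$ in the same way with roots on the first two components. Put
\begin{align*}
\mathbf S(\ell)={}&\sum_{j\in J}\QH^\bullet_{g,n-1}(\ell+\ell_j,\ell_{J\setminus j})+\int_0^\ell\QH^{\bullet\bullet}_{g-1,n+1}(u,\ell-u,\ell_J)\,du\\
&+{\sum}'\int_0^\ell\QH^\bullet_{g_1,1+|J_1|}(u,\ell_{J_1})\otimes\QH^\bullet_{g_2,1+|J_2|}(\ell-u,\ell_{J_2})\,du.
\end{align*}
Then $S_{g,n}(\ell,\ell_J)=\mathbf S(\ell)[e^{-\mu A}]\prod_{j\in J}\ell_j$.

Sample a surface from $\QH^\bullet_{g,n}(\ell,\ell_J)$. Given $\Sigma$ and the root, run the exploration of Proposition \ref{exist} independently of the field. On a local curve, we define the clock and $(L,R)$ from the perimeters of the cut-out surfaces. The next proof shows that they are well defined. We record $(L,R)$, the cut-out surfaces and the unexplored surface.

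\begin{lemma}\label{local}
Let $E_t=\{\ell+\underline L_t+\underline R_t>0\}$.
\begin{enumerate}
\item[(a)] On the event that $t<T$ and the curve up to time $t$ is local, the record has law
\[
1_{E_t}\,\mathbb P_t\otimes\QH^\bullet_{g,n}(\ell+Z_t,\ell_J).
\]
\item[(b)] On the event that the curve up to $T$ is local, the joint law of $T$, the record before $T$, and the unexplored surface at $T$ is
\[
1_{E_t}\,dt\ \mathbb P_t\otimes\mathbf S(\ell+Z_t),
\]
with $u$ restricted to $L_t-\underline L_t<u<\ell+L_t+\underline R_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition \ref{exist}, the factor $p(\Sigma)$ in $\QH$ is replaced by the value of $p$ on the unexplored surface. It therefore suffices to prove the statements with $\bP$ in place of $\QH$ and with $\Ex_\Sigma$ as the law of the curve.

Let $\cK$ be the final hull and $\cS'$ the unexplored surface. Call a system \emph{admissible} if it avoids $\cK$ and fills $\Sigma$, and sample one from $\Lambda_{\cS'}$. By \eqref{restr}, \eqref{Ex} and Proposition \ref{glue},
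\[
\bP(d\cS)\,\nu_\phi(dx)\,\Ex_\Sigma(d\cK)\,\Lambda_{\cS'}(d\be)=\bW(d\cS,d\be)\,\nu_\phi(dx)\,\Ex_D(d\cK),
\]
where $D$ is the face containing $x$. On the right, $D$ is a quantum disk, independent of the other faces given the lengths. Let $l$ and $r$ be the distances from $x$ to the two ends of its segment. We apply Proposition \ref{msw} in $D$, with the right end as target.

In (a), the hull avoids the arcs exactly when $l+\underline L_t>0$ and $r+\underline R_t>0$. The exploration replaces $D$ by a quantum disk in which $(l,r)$ becomes $(l+L_t,r+R_t)$. This translation preserves Lebesgue measure. So, given $(L,R)$ and the cut-out surfaces, $(\cS',\be)$ has law $\bW$ with a root sampled from quantum length, restricted to admissible systems.

In (b), the curve ends with a left jump that lands at a point $z$ of another segment of $D$. By the compensation formula and \eqref{disk}, a jump of size $v$ contributes
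\[
dt\,R_\gamma v^{-1-\theta}dv\,\QD_{0,1}(v)^\#=dt\,dv\,\QD_{0,1}(v).
\]
Thus $D$ is replaced by two faces, each with the weight that it has in $\bW$, and $dv$ is Lebesgue measure on the position of $z$. Cutting along $\cK$ matches the patterns on $\Sigma$ in which $x$ and $z$ lie on different segments of one face with the patterns on the cut surface in which the two copies of $z$ lie in different faces. This correspondence is bijective. So $(\cS',\be)$ has the law $\bW$ of the cut surface, with two boundary points sampled from quantum length, restricted to admissible systems.

If $z$ is on the $j$-th boundary component with $j\in J$, the two points lie at distance $\ell_j$ on one component of length $\ell+Z_t+\ell_j$. Otherwise they lie on two components, of lengths $u$ and $\ell+Z_t-u$. The hit is essential exactly when neither of these bounds a disk component. These are the terms of $\mathbf S$.

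In both parts, admissibility means that the arcs fill $\cS'$, end on the part of $\partial\Sigma$ not yet swallowed, and in (b) separate the two points. This is a condition on $\cS'$ and $(L,R)$ alone. It has positive $\Lambda_{\cS'}$-mass exactly under the stated inequalities, which say that the relevant parts of $\partial\Sigma$ are not entirely swallowed. Write $\bW=\bP\otimes\Lambda$ for the cut surface, and integrate both sides against a function of unit $\Lambda_{\cS'}$-mass on admissible systems. This removes the arcs and proves the lemma.
\end{proof}

\begin{proposition}\label{measure}
The clock is finite up to $T$. The joint law of $T$, the record before $T$, and the unexplored surface at $T$ is $1_{t<\zeta}\,dt\ \mathbb P_t\otimes\mathbf S(\ell+Z_t)$.
\end{proposition}
\begin{proof}
Cut the curve at the times $i2^{-k}$. Let $G_k$ be the event that $T$ is reached after finitely many pieces, each local in the surface in which it starts. A subpiece of a local piece is local, so $G_k$ increases with $k$. Apply Lemma \ref{local}(a) to each piece but the last, and (b) to the last. This shows that the law on $G_k$ is $dt\,\mathbb P_t\otimes\mathbf S(\ell+Z_t)$, restricted by the inequalities of the lemma for each piece.

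These inequalities force $t<\zeta$. Conversely, $L$ and $R$ are c\`adl\`ag and have no common jumps. So for almost every $(t,u)$ and almost every path with $t<\zeta$, all the inequalities hold when $k$ is large.

It remains to show that $\bigcup_kG_k$ has full measure. Let $0=\sigma_0<\dots<\sigma_m=T$ be the ends of the steps. Patches are open, so for $i<m$ the piece from $\sigma_{i-1}$ to slightly after $\sigma_i$ is local. The last step is local too. By Lemma \ref{local}, the clock is finite, continuous and strictly increasing on a local piece that starts at a dyadic time. By induction on $i$, we can choose a dyadic time slightly after each $\sigma_i$ with $i<m$, so that the pieces between these times are local. Hence $G_k$ holds for large $k$. Monotone convergence completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{recursion}]
Given $\Sigma$, the curve has zero Lebesgue measure and is independent of the field. By Proposition \ref{liouville}, it has zero quantum area. So $A$ is the sum of the areas of the cut-out disks and of the unexplored surface. Integrate $e^{-\mu A}$ in Proposition \ref{measure} and multiply by $\prod_{j\in J}\ell_j$.
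\end{proof}

\subsection{The Wiener--Hopf factorization}

For $\operatorname{Re}q>-M$, Appendix \ref{app:int} shows that
\begin{equation}\label{Phi}
\Phi(q):=\int_0^\infty\big(e^{-qx}F(x)-1+qx\big)\frac{dx}{x^{1+\theta}}=2\Gamma(-\theta)\Big(\frac M2\Big)^\theta\cos\theta\omega,\qquad q=M\cos\omega.
\end{equation}
Weighting $Z$ by $\prod_{s\le t}F(|\Delta Z_s|)$ gives a killed L\'evy process. Its exponent is defined by $\mathbb E[e^{-qZ_t}\prod F]=e^{-t\Psi(q)}$. Since $\fn=-2\cos\pi\theta$,
\[
\Psi(q)=-R_\gamma\big(\fn\Phi(q)+2\Phi(-q)\big)=\frac{4\pi R_\gamma}{\Gamma(1+\theta)}\Big(\frac M2\Big)^\theta\sin\theta\omega.
\]
We use the identity $\sin\theta\omega=2\theta\sin\frac\omega2\;{}_2F_1(\frac12+\theta,\frac12-\theta;\frac32;\sin^2\frac\omega2)$. It gives $\Psi(q)=\sqrt{M-q}\,\Psi_+(q)$, where $\Psi_+$ is analytic off $(-\infty,-M]$ and, near $z=0$,
\begin{equation}\label{plus}
\Psi_+(M-z)=\frac{2\sqrt2}\hbar\Big(1-\sum_{j\ge1}\frac{t_{j+1}(2z)^j}{(2j+1)!!}\Big).
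\end{equation}

\begin{lemma}\label{green}
There is a measure $\mathsf U$ on $[0,\infty)$ with Laplace transform $1/\Psi_+$. For $f\ge0$,
\[
\mathbb E\int_0^\zeta f(\ell+Z_t)\prod_{s\le t}F(|\Delta Z_s|)\,dt=\int_0^\ell\frac{e^{-Mx}}{\sqrt{\pi x}}\int_0^\infty f(\ell-x+y)\,\mathsf U(dy)\,dx.
\]
\end{lemma}
\begin{proof}
Just before the killing time, the infimum of the process and its height above the infimum are independent \cite[Chapter VI]{Ber}. Their transforms factor $\Psi(0)/\Psi$ into functions that are analytic and nonzero on $\operatorname{Re}q\le0$ and $\operatorname{Re}q\ge0$ respectively. These functions and their reciprocals grow at most polynomially.

The factors $(M-q)^{-1/2}$ and $1/\Psi_+$ have the same properties. Indeed, $\sin\theta\omega$ has no zero with $0\le\operatorname{Re}\omega\le\pi/2$ other than $\omega=0$, because $\theta<2$. By Liouville's theorem, the two factorizations agree up to constants. Finally, $\int_0^\infty e^{(q-M)x}(\pi x)^{-1/2}dx=(M-q)^{-1/2}$.
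\end{proof}

\subsection{Solution of the recursion}

Write $\hat W_{g,n}=e^{M\sum\ell_i}W_{g,n}$, and define $\hat S_{g,n}$ in the same way.

\begin{lemma}\label{annulus}
$\displaystyle\hat W_{0,2}(\ell_1,\ell_2)=\frac{\sqrt{\ell_1\ell_2}}{2\pi(\ell_1+\ell_2)}$.
\end{lemma}
\begin{proof}
Integrating by parts in $K_\theta(x)=\int_0^\infty e^{-x\cosh\omega}\cosh\theta\omega\,d\omega$ and using \eqref{disk}, we get
\[
W_{0,1}(x)=\frac1{2\pi}\int_M^\infty e^{-qx}\sqrt{q-M}\,\Psi_+(q)\,dq.
\]
Hence $\int W_{0,1}(x+y)\mathsf U(dy)=e^{-Mx}x^{-3/2}/(4\sqrt\pi)$. Since $S_{0,2}=\ell_2W_{0,1}(\ell_1+\ell_2)$, Theorem \ref{recursion} and Lemma \ref{green} give
\[
\hat W_{0,2}=\frac{\ell_2}{4\pi}\int_0^{\ell_1}x^{-1/2}(\ell_1+\ell_2-x)^{-3/2}dx=\frac{\sqrt{\ell_1\ell_2}}{2\pi(\ell_1+\ell_2)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{formula}]
Put $e_k(\ell)=\ell^{k+1/2}/\sqrt{2\pi}$ and $p_k(\ell)=\ell^k/(2^kk!)$. We show by induction on $2g-2+n>0$ that
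\begin{equation}\label{ansatz}
\hat W_{g,n}=\hbar^{2g-2+n}\sum C_g(k_1,\dots,k_n)\prod_ie_{k_i}(\ell_i),
\end{equation}
with finitely many nonzero coefficients, and we find the recursion that they satisfy.

The terms of $\hat S_{g,n}$ are computed from two identities, in which $(-1)!!=1$:
\begin{align}
\int_0^\ell e_a(u)e_b(\ell-u)\,du&=\tfrac12(2a+1)!!\,(2b+1)!!\,p_{a+b+2}(\ell),\label{i1}\\
y\,e_m(\ell+y)+2\int_0^\ell\hat W_{0,2}(u,y)\,e_m(\ell-u)\,du&=\sum_{k+d=m+1}\frac{(2m+1)!!}{(2d-1)!!}\,p_k(\ell)\,e_d(y).\label{i2}
\end{align}
The first is a beta integral. For the second, note that $\sqrt y(\ell+y)^{m+1/2}$ is analytic in $y$ off $[-\ell,0]$. By Cauchy's formula, its polynomial part at infinity is
\[
\sqrt y(\ell+y)^{m+1/2}+\frac1\pi\int_0^\ell\frac{\sqrt u(\ell-u)^{m+1/2}}{u+y}\,du=\sum_{k=0}^{m+1}\binom{m+1/2}{k}\ell^ky^{m+1-k}.
\]
Multiplying by $\sqrt{y/2\pi}$ gives \eqref{i2}.

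Two cases are not covered by these identities. The same argument for $\sqrt{y(\ell+y)}/(\ell+y+z)$, which has an extra pole at $y=-\ell-z$, gives $\hat S_{0,3}(\ell,y,z)=e_0(y)e_0(z)$. Direct integration gives $\hat S_{1,1}=\ell/16=p_1/8$.

In every case $\hat S_{g,n}$ is thus a polynomial in $\ell$. Theorem \ref{recursion} and Lemma \ref{green} become
\[
\hat W_{g,n}=I^{1/2}\,\Psi_+(M-\partial_\ell)^{-1}\hat S_{g,n},\qquad I^{1/2}f(\ell)=\int_0^\ell\frac{f(\ell-x)}{\sqrt{\pi x}}\,dx.
\]
We have $I^{1/2}p_k=2\sqrt2\,e_k/(2k+1)!!$ and $2\partial_\ell p_k=p_{k-1}$. This proves \eqref{ansatz}. By \eqref{plus}, \eqref{i1} and \eqref{i2}, comparing coefficients gives
\begin{equation}\label{dvv}
\begin{split}
(2k+1)!!\,C_g(k,d_J)={}&\sum_{j\ge1}t_{j+1}\frac{(2k+2j+1)!!}{(2j+1)!!}C_g(k+j,d_J)\\
&+\sum_{i\in J}\frac{(2k+2d_i-1)!!}{(2d_i-1)!!}C_g(k+d_i-1,d_{J\setminus i})\\
&+\frac12\sum_{a+b=k-2}(2a+1)!!(2b+1)!!\Big[C_{g-1}(a,b,d_J)+\sum C_{g_1}(a,d_{J_1})C_{g_2}(b,d_{J_2})\Big]+\epsilon.
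\end{split}
\end{equation}
Coefficients of types $(0,1)$ and $(0,2)$, and those with a negative index, are zero here. The term $\epsilon$ equals $1$ for $C_0(0,0,0)$, equals $1/8$ for $C_1(1)$, and vanishes otherwise.

With all $t_d=0$, equation \eqref{dvv} is the Witten--Kontsevich theorem in the form of \cite{DVV,Kon}. Insert $e^{\sum t_d\tau_d}$ in that theorem. The terms in which $\tau_k$ merges with an inserted $\tau_{j+1}$ produce exactly the first line of \eqref{dvv}. So the numbers \eqref{times} satisfy \eqref{dvv}. A solution with finite support for each $(g,n)$ is unique, by induction on $2g-2+n$ and downward induction on $k$. Hence $C_g(k_1,\dots,k_n)=\dd{\tau_{k_1}\cdots\tau_{k_n}}_g$.
\end{proof}

\subsection{Removing a loop}

\begin{proposition}\label{remove}
Sample $(\cS,\Gamma)$ from $\QH_{g,n}$ and choose a member of $\Gamma$ from the counting measure. The resulting law is
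\[
\fn\int_0^\infty t\,\Weld\big(\QH_{g,n+1}(\cdot,t),\QD(t)\big)\,dt,
\]
where the welding is uniform and the other loops form the decoration of $\QH_{g,n+1}$.
\end{proposition}
\begin{proof}
Let $\mathsf I_\Sigma(d\Omega)$ be the intensity of the filled contractible clusters of the soup. By the Mecke formula and the strong Markov property of Poisson processes, given such a cluster $\Omega$, the loops outside it form a soup in $\Sigma\setminus\Omega$. So $\Gamma$ has intensity $p(\Sigma\setminus\Omega)\mathsf I_\Sigma(d\Omega)$ on $\cC$, and the other loops have the stated law. Also $\mathsf I_\Sigma=e^{-\frac c2\mm_\Sigma(\Omega,\Sigma\setminus U)}\mathsf I_U$ on $\{\Omega\subset U\}$. It suffices to prove
\begin{equation}\label{PI}
\bP_{g,n}\otimes\mathsf I_\Sigma=\fn\int_0^\infty t\,\Weld\big(\bP_{g,n+1}(\cdot,t),\QD(t)\big)\,dt.
\end{equation}

Consider first the disk. By \cite{ACSWa} (see \cite[Section 3.1]{SWX}), the law in the proposition is $\int t\,\Weld(\QH_2(\cdot,t),\QD(t))dt$, where
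\[
|\QH_2(a,b)|=\frac{\fn}{2\pi\sqrt{ab}\,(a+b)}.
\]
By Lemma \ref{annulus} with $\mu\downarrow0$, the measure $\fn\QH_{0,2}$ has the same law of boundary lengths.

Ang, Remy and Sun \cite{ARS2} proved that $\QH_2=\int\LF_\tau\,m(d\tau)$ for some measure $m$ on the modulus $\tau$. They also proved that the boundary lengths $a,b$ satisfy $\LF_\tau[be^{-b}a^{\mathrm ix}]=\varrho(x)e^{-\pi\gamma^2\tau x^2/4}$ for real $x$, where $\varrho$ is nonzero and independent of $\tau$. The law of $(a,b)$ thus determines the Laplace transform of $m$. By Proposition \ref{liouville}, $\fn\QH_{0,2}$ is also a mixture of the $\LF_\tau$, so $\QH_2=\fn\QH_{0,2}$. Dividing by $p>0$ gives \eqref{PI} for the disk.

In general, sample from $\Lambda_{\cS\setminus\Omega}$ a system that avoids $\Omega$ and fills $\Sigma$. By \eqref{restr} and the restriction property of $\mathsf I$, the joint law is $\bW_{g,n}\otimes\mathsf I_D$, summed over the faces $D$. The disk case replaces $D$ by $\fn\int t\,\Weld(\bP_{0,2}(\cdot,t),\QD(t))dt$. Sample one more arc across the annulus $D\setminus\Omega$. By Proposition \ref{glue} for the annulus, the exterior of $\Omega$ is now welded from disks with the weights of $\bW_{g,n+1}$. Integrating out the arcs as in Lemma \ref{local} gives \eqref{PI}.
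\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
In \cite{SWX}, $\QH_n$ is obtained by removing $n-1$ distinct outermost loops from a quantum disk and dividing by $\prod_{i\ge2}\ell_i|\QD(\ell_i)|$. One of these loops carries a marked point, whose weight cancels against the normalization used there. Applying Proposition \ref{remove} $n-1$ times gives $\QH_n=\fn^{n-1}\QH_{0,n}$.
\end{proof}

\section{LQG and $\gamma$-deformed Weil--Petersson volumes}\label{sec:wp}

\begin{proof}[Proof of Theorem \ref{wp}]
For $|\operatorname{Im}\lambda|<\frac12$, formula 6.621.3 of \cite{GR} gives
\[
\int_0^\infty\frac{\ell^ke^{-M\ell}}{\sqrt{2\pi\ell}}K_{\mathrm i\lambda}(M\ell)\,d\ell=\frac\pi{2\sqrt M\cosh\pi\lambda}\,\frac{(\frac12+\mathrm i\lambda)_k(\frac12-\mathrm i\lambda)_k}{k!\,(2M)^k}.
\]
Apply this to each variable in \eqref{formula}. The resulting sum is the one in \eqref{V}, and it is homogeneous of degree $3g-3+n$ in $1/(2M)$. This proves the first assertion.

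Now take $1/(2M)=2\pi^2/\theta^2$ and $\lambda_i=\theta b_i/2\pi$, and let $\theta\to\infty$. The $i$-th factor in \eqref{V} tends to $(b_i^2/2)^{k_i}/k_i!$, and $t_{j+1}\to-(-2\pi^2)^j/j!$. These limiting times insert the class $e^{2\pi^2\kappa_1}$ \cite{MS}. Since the sum is finite, its limit is
\[
\int_{\overline{\mathcal M}_{g,n}}\exp\Big(2\pi^2\kappa_1+\tfrac12\sum_ib_i^2\psi_i\Big),
\]
which is the Weil--Petersson volume \cite{Mir}.
\end{proof}

In the same limit, \eqref{dvv} becomes the system of Virasoro constraints that Mulase and Safnuk \cite{MS} identified with Mirzakhani's recursion.

\appendix
\section{Proof of Lemma \ref{rect}}\label{app:rect}

An essential annulus in $\Sigma'$ is essential in $\Sigma$, so its modulus is bounded in terms of $\Sigma$. If $\Sigma'$ is an annulus, it is a flat cylinder of height $1$ whose circumference is bounded below, and the lemma follows.

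Otherwise, give $\Sigma'$ its hyperbolic metric with geodesic boundary, and consider its double. We use the collar lemma and the compactness of thick parts \cite{Bus}. By the modulus bound, no very short closed geodesic of the double lies in one half or on $\partial\Sigma'$. A very short geodesic that crosses $\partial\Sigma'$ meets its mirror image, and hence equals it. It is therefore the double of an essential arc orthogonal to the boundary.

Suppose that the injectivity radius of the double at $x'$ is below a small constant. Then $x'$ lies deep in the collar of such a geodesic. Half of this collar is conformally a long rectangle with essential vertical crossings, and it contains the rectangle that we need.

Suppose now that the lemma fails along a sequence $(\Sigma'_k,x'_k)$, with $\delta\to0$. By the previous paragraph, the injectivity radii at $x'_k$ are bounded below. A subsequence then converges, in the pointed sense, to a finite-area surface $(Y,y)$ with geodesic boundary. Its ends, if any, are spikes between two boundary geodesics.

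If $Y$ is compact, choose an essential simple arc from $y$. Otherwise, choose two simple arcs from $y$ that agree until they enter a spike and then end on its two sides. In $\Sigma'_k$ these differ by a short essential arc, so at least one of them is essential. In either case, a fixed rectangular neighborhood of the chosen arc embeds in infinitely many $\Sigma'_k$, with bounded quasiconformal distortion. Its image is conformally a rectangle of bounded aspect ratio, in which $x'_k$ stays away from the corners. This is a contradiction. \qed

\section{Proof of the integral formula \eqref{Phi}}\label{app:int}

For $|\theta|<1$, formula 6.611.3 of \cite{GR} reads
\[
\int_0^\infty K_\theta(x)e^{-x\cos\omega}dx=\frac{\pi\sin\theta\omega}{\sin\pi\theta\,\sin\omega}.
\]
Differentiate once in $\cos\omega$. Both sides then continue analytically to $|\theta|<2$. By \eqref{disk}, this shows that the two sides of \eqref{Phi} have the same second derivative in $q$. As $q\to+\infty$, both sides equal $\Gamma(-\theta)q^\theta+O(q^{\theta-2})$; on the left this follows from $F(x)=1+O(x^2)$. Their difference is affine and tends to zero, so it vanishes. \qed

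\begin{thebibliography}{99}\small
\bibitem{AJM} J. Ambj{\o}rn, J. Jurkiewicz, Yu. Makeenko. Multiloop correlators for two-dimensional quantum gravity. \emph{Phys. Lett. B} 251 (1990).
\bibitem{ACSWa} M. Ang, G. Cai, X. Sun, B. Wu. SLE loop measure and Liouville quantum gravity. arXiv:2409.16547.
\bibitem{ACSWb} M. Ang, G. Cai, X. Sun, B. Wu. Integrability of conformal loop ensemble: imaginary DOZZ formula and beyond. arXiv:2107.01788.
\bibitem{AHS1} M. Ang, N. Holden, X. Sun. Conformal welding of quantum disks. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{AHS2} M. Ang, N. Holden, X. Sun. Integrability of SLE via conformal welding of random surfaces. \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{ARS1} M. Ang, G. Remy, X. Sun. FZZ formula of boundary Liouville CFT via conformal welding. arXiv:2104.09478.
\bibitem{ARS2} M. Ang, G. Remy, X. Sun. The moduli of annuli in random conformal geometry. arXiv:2203.12398.
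\bibitem{Ber} J. Bertoin. \emph{L\'evy Processes}. Cambridge University Press, 1996.
\bibitem{BG} G. Borot, E. Garcia-Failde. Nesting statistics in the $O(n)$ loop model on random maps of arbitrary topologies. arXiv:1609.02074.
\bibitem{Bud} T. Budd. The peeling process of infinite Boltzmann planar maps. \emph{Electron. J. Combin.} 23 (2016).
\bibitem{Bus} P. Buser. \emph{Geometry and Spectra of Compact Riemann Surfaces}. Birkh\"auser, 1992.
\bibitem{DVV} R. Dijkgraaf, H. Verlinde, E. Verlinde. Loop equations and Virasoro constraints in non-perturbative two-dimensional quantum gravity. \emph{Nucl. Phys. B} 348 (1991).
\bibitem{EO} B. Eynard, N. Orantin. Invariants of algebraic curves and topological expansion. \emph{Commun. Number Theory Phys.} 1 (2007).
\bibitem{GR} I. Gradshteyn, I. Ryzhik. \emph{Table of Integrals, Series, and Products}. 7th ed., Academic Press, 2007.
\bibitem{Hat} A. Hatcher. On triangulations of surfaces. \emph{Topology Appl.} 40 (1991).
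\bibitem{Kon} M. Kontsevich. Intersection theory on the moduli space of curves and the matrix Airy function. \emph{Comm. Math. Phys.} 147 (1992).
\bibitem{Law} G. Lawler. Partition functions, loop measure, and versions of SLE. \emph{J. Stat. Phys.} 134 (2009).
\bibitem{LSW} G. Lawler, O. Schramm, W. Werner. Conformal restriction: the chordal case. \emph{J. Amer. Math. Soc.} 16 (2003).
\bibitem{LW} G. Lawler, W. Werner. The Brownian loop soup. \emph{Probab. Theory Related Fields} 128 (2004).
\bibitem{MT} T. Mertens, G. Turiaci. Liouville quantum gravity -- holography, JT and matrices. arXiv:2006.07072.
\bibitem{MSW17} J. Miller, S. Sheffield, W. Werner. CLE percolations. \emph{Forum Math. Pi} 5 (2017).
\bibitem{MSW22} J. Miller, S. Sheffield, W. Werner. Simple conformal loop ensembles on Liouville quantum gravity. \emph{Ann. Probab.} 50 (2022).
\bibitem{MW} J. Miller, H. Wu. Intersections of SLE paths: the double and cut point dimension of SLE. \emph{Probab. Theory Related Fields} 167 (2017).
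\bibitem{Mir} M. Mirzakhani. Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces. \emph{Invent. Math.} 167 (2007); Weil--Petersson volumes and intersection theory on the moduli space of curves. \emph{J. Amer. Math. Soc.} 20 (2007).
\bibitem{MSS} G. Moore, N. Seiberg, M. Staudacher. From loops to states in two-dimensional quantum gravity. \emph{Nucl. Phys. B} 362 (1991).
\bibitem{MS} M. Mulase, B. Safnuk. Mirzakhani's recursion relations, Virasoro constraints and the KdV hierarchy. \emph{Indian J. Math.} 50 (2008).
\bibitem{SchW} O. Schramm, D. Wilson. SLE coordinate changes. \emph{New York J. Math.} 11 (2005).
\bibitem{She09} S. Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147 (2009).
\bibitem{She16} S. Sheffield. Conformal weldings of random surfaces: SLE and the quantum gravity zipper. \emph{Ann. Probab.} 44 (2016).
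\bibitem{SWW} S. Sheffield, S. Watson, H. Wu. Simple CLE in doubly connected domains. arXiv:1410.6132.
\bibitem{SW} S. Sheffield, W. Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. \emph{Ann. of Math.} 176 (2012).
\bibitem{SWX} X. Sun, B. Wu, S. Xu. String equation for conformal loop ensemble on Liouville quantum gravity sphere. arXiv:2609.17826.
\bibitem{Wit} E. Witten. Two-dimensional gravity and intersection theory on moduli space. \emph{Surveys in Differential Geometry} 1 (1991).
\end{thebibliography}
\end{document}
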